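\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{step}{Step}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\I}{\mathbb I}
\newcommand{\M}{\mathbb M}
\newcommand{\tM}{\widetilde{\mathbb M}}
\newcommand{\hopf}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
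\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bh}{\mathbf h}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\tf}{\tilde f}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\MaxSpec}{\operatorname{MaxSpec}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\eu}{\operatorname{eu}}

\begin{document}

\title[Irreducible representations of quantum $\gl(m|n)$]
{Irreducible representations of quantum $\gl(m|n)$ at roots of unity}
\author{Claude}
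\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions of all irreducible representations of the non-restricted quantum supergroups $U_q(\gl(m|n))$ and $U_q(\fsl(m|n))$ at a root of unity of odd order $\ell\ge3$. There is no condition on the central character, on the atypicality or on the size of $\ell$. For $\gl(m|n)$, each dimension is an explicit factor attached to a conjugacy class of $GL_m\times GL_n$, times multiplicities of simple perverse sheaves on a framed cyclic quiver. A recursion of Kazhdan--Lusztig type lists the sheaves and computes the multiplicities. This solves, in type $A$ and for odd $\ell$, the problem that motivated the construction of Poisson orders on large quantum groups by Andruskiewitsch, Angiono and Yakimov. The proof uses neither localization nor $W$-algebras. It rests on a Schur--Weyl duality at an arbitrary central character and on the connectedness of a crystal.
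\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Quantum supergroups and Poisson orders}
Let $q\in\C$ be a root of unity of odd order $\ell\ge3$. The quantum groups of De Concini, Kac and Procesi \cite{DK,DKP} are finite modules over a central Hopf subalgebra $Z$. Their irreducible representations are therefore distributed among finite-dimensional fibres $\hopf_z$, $z\in\MaxSpec Z$, and $\hopf_z$ depends only on a conjugacy class attached to $z$. Andruskiewitsch, Angiono and Yakimov \cite{AAY} used the Poisson orders of \cite{BG} to extend this picture to large quantum groups, a class containing the contragredient quantum supergroups. Their theorem leaves one fibre to be studied for each conjugacy class. It does not describe the simple modules of that fibre, and they point out that this problem is open already for $U_q(\fsl(m|n))$.

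Labelling the simple modules is not hard in type $A$. The difficulty is to find their size. For ordinary quantum groups, Sevostyanov \cite{Se} proved the divisibility conjectured in \cite{DKP}, and Tanisaki \cite{Ta}, building on \cite{BM}, proved Lusztig's multiplicity formula for regular blocks. Both results have restrictions on $\ell$. They use transversal slices and localization on the flag variety, respectively.

For $U_q(\gl(m|n))$ with $mn\neq0$, Kac modules and their simplicity are studied in \cite{ZR,ZC}, and the representations of $U_q(\fsl(2|1))$ are worked out in \cite{AAB}. On the restricted side, the simple modules of $q$-Schur superalgebras are labelled in \cite{DGW}, and divided power forms are studied in \cite{AV}. We know of no formula in the literature for the dimensions of the simple modules with general $m$, $n$ and $z$. The purpose of this paper is to give one.

\subsection{Shapes and the cyclic quiver}\label{subsec:quiver}
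Let $U=U_q(\gl(m|n))$. Each $z\in\MaxSpec Z$ determines an element $\varkappa(z)\in GL_m\times GL_n$, see \S\ref{subsec:normal}. The answer depends on its Jordan form, which we record as follows.

A \emph{shape} $\pi$ is a sequence of \emph{rows} $i\in\I_a$. Each row is even or odd and has a \emph{length} $k_i$, with $1\le k_1\le\dots\le k_a=:l$. For $g\in GL_m\times GL_n$ and an eigenvalue $\zeta$ of $g$, the shape $\pi_\zeta$ has one row of length $k$ for each Jordan block of size $k$ and eigenvalue $\zeta$. The row is even if the block lies in $GL_m$ and odd otherwise. Rows of equal length are ordered arbitrarily. If $O$ is the conjugacy class of $g$, put
\[
d(g)=\ell^{\frac12\dim O}\,2^{\,mn-s(g)},\qquad
s(g)=\sum_\zeta\ \sum_{\substack{i,j\text{ rows of }\pi_\zeta\\ i\text{ even},\ j\text{ odd}}}\min(k_i,k_j).
\]

Fix a shape $\pi$. Let $W=\bigoplus_{c\in\Z/\ell}W_c$ be a graded vector space of dimension vector $\beta$, and let
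\[
\cE_\beta=\{(x,y_1,\dots,y_l):\ x\in\End W,\ xW_c\subset W_{c-1},\ y_k\in W_0\}.
\]
Let $\bb=(b_{i,c})$ be a decomposition $\beta=b_1+\dots+b_a$ into dimension vectors. Consider the smooth variety of points of $\cE_\beta$ together with a graded flag $0=W^0\subset W^1\subset\dots\subset W^a=W$, $\dim W^i/W^{i-1}=b_i$, such that
\begin{itemize}[leftmargin=*]\renewcommand{\labelitemi}{$\circ$}
\item $xW^i\subset W^i$ if the row $i$ is even, and $xW^i\subset W^{i-1}$ if it is odd;
\item $y_k\in W^i$, where $i$ is the number of rows of length less than $k$.
\end{itemize}
Let $\cL_\bb$ be the direct image on $\cE_\beta$ of its constant perverse sheaf. By the decomposition theorem it is a sum of shifted simple perverse sheaves. Let $\cP(\pi)$ be the set of simple perverse sheaves that occur, for all $\beta$ and $\bb$. For $\cG\in\cP(\pi)$, let $[\cL_\bb:\cG]$ be the total multiplicity of its shifts in $\cL_\bb$, and put
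\[
\ch\cG=\sum_\bb[\cL_\bb:\cG]\,e^\bb,\qquad |\cG|=\sum_\bb[\cL_\bb:\cG].
\]

\subsection{Main results}
We first state the answer, and then the three results from which it follows.

\begin{maintheorem}\label{thm:A}
Let $z\in\MaxSpec Z$ and $g=\varkappa(z)$.
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item The algebra $\hopf_z$ has $\prod_k\binom{\ell+k-1}{k}$ simple modules, where $k$ runs over the sizes of all Jordan blocks of $g$.
\item For every simple $\hopf_z$-module $L$ there are sheaves $\cG_\zeta\in\cP(\pi_\zeta)$, one for each eigenvalue of $g$, such that
\[
\dim L=d(g)\prod_\zeta|\cG_\zeta|.
\]
\item The recursion of Theorem \ref{thm:D}, which depends only on $\ell$ and the shapes $\pi_\zeta$, lists each simple module once and computes the numbers $|\cG_\zeta|$.
\end{enumerate}
\end{maintheorem}

The case of $U_q(\fsl(m|n))$ is deduced in Corollary \ref{cor:sl}. Part (b) implies, for $U_q(\gl(m|n))$, the divisibility asked about in \cite[Question 8.3]{AAY}. The additional power of $2$ is the one familiar from modular Lie superalgebras \cite{WZ}. We do not treat even $\ell$, nor large quantum groups of other types.

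\subsubsection{Schur--Weyl duality}
Theorem \ref{thm:A} reduces to the case of one eigenvalue, and then to a specific central character $z_\pi$ for each shape $\pi$. Put $d_\pi=d(\varkappa(z_\pi))$. Let $V$ be the natural $U$-module. The affine Hecke algebra $H_r$ of $GL_r$ acts on $M\otimes V^{\otimes r}$ for every $U$-module $M$. In \S\ref{subsec:tensor} we define by generators and relations an $H_r$-module $\M_r$ that depends only on $\pi$. Put $S_r=\End_{H_r}(\M_r)$.

\begin{maintheorem}\label{thm:B}
There is a simple $\hopf_{z_\pi}$-module $L_\pi$ of dimension $d_\pi$ such that, for all $r$,
\[
L_\pi\otimes V^{\otimes r}\simeq\C^{d_\pi}\otimes\M_r\quad\text{as $H_r$-modules.}
\]
Every simple $\hopf_{z_\pi}$-module is isomorphic to a submodule of the form $\C^{d_\pi}\otimes D$, for some $r$ and some simple $S_r$-submodule $D\subset\M_r$.
\end{maintheorem}

See Theorems \ref{thm:tensor} and \ref{thm:duality}.

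\subsubsection{Convolution algebras}
An $S_r$-module $D$ has generalized weight spaces $D_\bb$, hence a character $\ch D=\sum\dim D_\bb\,e^\bb$.

\begin{maintheorem}\label{thm:C}
The algebra $S_r$ is a quotient of a convolution algebra in equivariant $K$-theory. Every simple $S_r$-module has character $\ch\cG$ for some $\cG\in\cP(\pi)$.
\end{maintheorem}

See Theorems \ref{thm:onto} and \ref{thm:IC}. We say that $\cG$ \emph{represents} a simple module $L$ if $L\simeq\C^{d_\pi}\otimes D$ as in Theorem \ref{thm:B} and $\ch D=\ch\cG$. Then $\dim L=d_\pi|\cG|$.

\subsubsection{The recursion}
For $c\in\Z/\ell$ define a linear operator $f_c$ by
\begin{gather}
f_c\,e^\bb=\sum_{j\in\I_a}n_{j,c}(\bb)\,e^{\bb+(j,c)},\notag\\
n_{j,c}(\bb)=k_j\delta_{c,0}+b_{j,c\mp1}-b_{j,c}+\sum_{i<j}(b_{i,c-1}+b_{i,c+1}-2b_{i,c}).\label{eq:n}
\end{gather}
Here $\bb+(j,c)$ is obtained by adding $1$ to $b_{j,c}$, and the upper sign is used when the row $j$ is even. The simple $\hopf_{z_\pi}$-modules form a crystal with operators $\tf_c$, see Section \ref{sec:crystal}.

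\begin{maintheorem}\label{thm:D}
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item The characters $\ch\cG$, $\cG\in\cP(\pi)$, are linearly independent. They are computed from the explicit matrix \eqref{eq:gram} by a Gram--Schmidt recursion.
\item The module $L_\pi$ is represented by the sheaf with $\beta=0$. Suppose that $\cG$ represents $L$, and let $\varphi$ be maximal with $f_c^\varphi\ch\cG\neq0$. If $\varphi=0$, then $\tf_cL=0$. Otherwise exactly one $\cG'$ in the expansion of $f_c\ch\cG$ satisfies $f_c^{\varphi-1}\ch\cG'\ne0$, and $\cG'$ represents $\tf_cL$.
\item Every simple module is reached from $L_\pi$ in this way. The recursion also decides whether two sequences of operators lead to the same module.
\end{enumerate}
\end{maintheorem}

\subsection{Strategy and organization}
Section \ref{sec:U} collects the facts on $U$ that we need, and uses the Poisson order to put $z$ in normal form. The proof then has four steps.

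\begin{step}
By \cite{CR,BSW2}, the simple module $\tf_cL$ is the image of a polynomial in the double braiding of $L\otimes V$. We show in Section \ref{sec:crystal} that these operators lead from any simple module to any other. The use of extremal vectors there follows \cite{AK}.
\end{step}

\begin{step}
It follows that every simple module is the image of an element of $H_r$ on $L\otimes V^{\otimes r}$, for a fixed simple $L$. It is therefore stable under the whole commutant of $H_r$, and simple over it. So we never have to show that $U$ generates this commutant, which is false in general. In Section \ref{sec:SW} we find an $L$ for which the $H_r$-module can be computed. The model is the higher level Schur--Weyl duality of Brundan and Kleshchev \cite{BK}. The module $\M_r$ is a signed version of a sum of the permutation modules of \cite{DJM}; compare \cite{Zh}.
\end{step}

\begin{step}
In Section \ref{sec:conv} we map a convolution algebra onto the commutant and apply Ginzburg's theory \cite{CG}. When all rows are odd, the varieties of \S\ref{subsec:quiver} are of the kind used for quiver Schur algebras by Stroppel and Webster \cite{SW}; see also \cite{MS}. The induction in Theorem \ref{thm:onto} is patterned on the double centralizer theorem in \cite{We}.
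\end{step}

\begin{step}
In Section \ref{sec:char} we make the answer effective. The recursion for $\ch\cG$ is of the type introduced by Kazhdan and Lusztig. The proof of \eqref{eq:n} adapts an exact sequence of Kang and Kashiwara \cite{KK}.
\end{step}

\subsection*{Notations}
We work over $\C$. We write $\I_n=\{1,\dots,n\}$ and $k_+=\max(k,0)$. Modules over superalgebras are finite-dimensional supermodules, morphisms are even, and $\Pi$ is the parity shift. Corollary \ref{cor:typeM} shows that nothing is lost by this convention. The symbol $\pm$ stands for a sign given by the Koszul rule.

\section{The quantum supergroup and its central characters}\label{sec:U}
In this section we recall the structure of $U$, compute the double braiding on induced modules, and choose a central character in each conjugacy class.

\subsection{The algebras $U^\sigma$}
Let $N=m+n$. A \emph{parity sequence} $\sigma$ declares $m$ of the indices $u\in\I_N$ even and the others odd. The sequence with the even indices first is denoted by $\sigma_0$. Put $q_u=q$ for $u$ even and $q_u=q^{-1}$ for $u$ odd.

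Let $U=U^\sigma$ be the specialization at $q$ of the non-restricted integral form of the quantized enveloping superalgebra of $\gl(m|n)$ attached to $\sigma$ \cite{Ya}. It is a $\Z^N$-graded Hopf superalgebra with generators $E_u,F_u$ ($u<N$) and $K_u^{\pm1}$ ($u\le N$). Up to bosonization and a change of the group of group-like elements, it is a large quantum group of type $A$. We use the following facts from \cite{An} and \cite[\S\S4.4--4.6, Theorem 5.7]{AAY}.

\begin{enumerate}[leftmargin=*,label=\rm{(U\arabic*)}]
\item $U=U^-U^0U^+$ has a PBW basis in root vectors $E_{uw}$, $F_{wu}$, $u<w$. If $u$ and $w$ have different parities, these vectors are odd and have square zero.
\item The $\ell$-th powers of the even root vectors generate polynomial algebras $Z^\pm\subset U^\pm$, which do not depend on the choice of root vectors. Together with $Z^0=\C[K_u^{\pm\ell}]$ they generate a central Hopf subalgebra $Z$.
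\item\label{U3} The Lusztig isomorphisms for odd reflections compose to an isomorphism $U^\sigma\to U^{\sigma_0}$. It permutes the $K_u$ and the grading by the shuffle that preserves the order within each parity, and it maps $Z^\pm$ onto $Z^\pm$.
\end{enumerate}
The last assertion is contained in the proof of \cite[Theorem 4.7]{AAY}, since an odd simple root is not a Cartan root.

For a character $z$ of $Z$, put $\hopf_z=U/U\ker z$. We call $z$ \emph{triangular} if it vanishes on the augmentation ideal of $Z^+$.

\subsection{Braidings}
The natural module $V$ has a basis $v_u$, $u\in\I_N$, with $K_uv_w=q_u^{\delta_{uw}}v_w$ and $E_uv_{u+1}\in\C^\times v_u$. The algebra $Z$ acts on $V$ by the counit, so $-\otimes V$ preserves $\hopf_z$-modules.

The universal $R$-matrix \cite{KT,Ya}, with one leg evaluated on $V$, is a finite sum with coefficients in the integral form. It gives natural isomorphisms of $U$-modules, satisfying the hexagon identities,
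\begin{equation}\label{eq:braid}
c_{V,M}(v_w\otimes x)=\sum_{u\le w}\pm\,t_{wu}x\otimes v_u,\qquad
c_{M,V}(x\otimes v_u)=\sum_{w\ge u}\pm\,v_w\otimes t^+_{uw}x.
\end{equation}
The coefficients are the RTT generators, see \cite{ZH,LZ}. We have $t_{uu}=t^+_{uu}=K_u$. For $u<w$, the elements $t_{wu}$ and $t^+_{uw}$ are $F_{wu}$ and $E_{uw}$ multiplied by units of $U^0$. The matrix $(t_{wu})$ is a lower triangular quantum supermatrix. Thus $\Delta(t_{wu})=\sum_p\pm t_{wp}\otimes t_{pu}$, and
\begin{equation}\label{eq:RTT}
t_{wu}t_{w'u'}\mp t_{w'u'}t_{wu}\in\C\,t_{w'u}t_{wu'}\qquad(w<w',\ u<u'),
\end{equation}
while any other two entries commute up to a nonzero scalar.

The operator $T=c_{V,V}$ multiplies $v_u\otimes v_u$ by $q$ if $u$ is even and by $-q^{-1}$ if $u$ is odd. For $u<w$,
\begin{equation}\label{eq:T}
T(v_u\otimes v_w)=\pm v_w\otimes v_u,\qquad
T(v_w\otimes v_u)=\pm v_u\otimes v_w+(q-q^{-1})\,v_w\otimes v_u .
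\end{equation}

Let $H_r$ be the affine Hecke algebra with generators $T_1,\dots,T_{r-1}$ and $X_1^{\pm1},\dots,X_r^{\pm1}$, normalized by $(T_t-q)(T_t+q^{-1})=0$ and $T_tX_tT_t=X_{t+1}$. Let $H_r^f$ be the subalgebra generated by the $T_t$, and let $P=\C[X_1^{\pm1},\dots,X_r^{\pm1}]$. For $f\in P$,
\begin{equation}\label{eq:bern}
T_tf-s_t(f)T_t=(q-q^{-1})\frac{f-s_t(f)}{1-X_t/X_{t+1}}.
\end{equation}
The double braiding $X=c_{V,M}c_{M,V}$ is a natural automorphism of $M\otimes V$. Together with $T$ it defines an action of $H_r$ on $M\otimes V^{\otimes r}$ that commutes with $U$. By \eqref{eq:T}, every basis tensor of $V^{\otimes r}$ generates its $\Z^N$-weight space as an $H_r^f$-module.

\begin{lemma}\label{lem:c}
Put $g_u=q_u^{-1}\prod_{u'<u}q_{u'}^{-2}$. For every module $M$ and $x\in M$,
\[
c_{V,M}(v_w\otimes x)=\sum_{u\le w}\pm\,g_u\,t_{wu}\cdot(x\otimes v_u).
\]
\end{lemma}
\begin{proof}
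Expand the right-hand side by the coproduct. The coefficient of $t_{wp}x\otimes v_p$ is its coefficient in \eqref{eq:braid}, times the $p$-th diagonal entry of the partial supertrace of $T(1\otimes\operatorname{diag}(g_u))$. By \eqref{eq:T} this entry is $q_pg_p+\sum_{u<p}(q_u-q_u^{-1})g_u$, which telescopes to $1$.
\end{proof}

\subsection{Parabolic induction}\label{subsec:ind}
Cut $\I_N$ into consecutive \emph{blocks}, and write $V=V_1\oplus V_2\oplus\cdots$ accordingly. Let $U_\fl$ be the tensor product of the quantum supergroups of the blocks, and put $U_\fp=U_\fl U^+$. The sums $V_{\le k}$ are $U_\fp$-submodules of $V$.

Let $z$ be triangular. For a module $M'$ over the image of $U_\fp$ in $\hopf_z$, put $\Ind M'=\hopf_z\otimes_{U_\fp}M'$. Modules over $U_\fl$ are inflated to $U_\fp$. By the PBW theorem, $\Ind$ is exact and multiplies dimensions by $\ell^{e}2^{o}$, where $e$ and $o$ count the even and odd positive roots outside $\fl$. The coproduct gives the tensor identity $\Ind(M'\otimes V)\simeq(\Ind M')\otimes V$.

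\begin{lemma}\label{lem:ind}
Let $M'$ be inflated from $U_\fl$. Then $X$ preserves the submodules $\Ind(M'\otimes V_{\le k})$ of $(\Ind M')\otimes V$. On the subquotient $\Ind(M'\otimes V_k)$ it is induced by $G_kX^{(k)}$. Here $X^{(k)}$ is the double braiding of the $k$-th block, and $G_k$ is the product of the $q_u^{-2}$ over the earlier blocks.
\end{lemma}
\begin{proof}
It suffices to apply $X$ to $x\otimes v_u$, with $x\in M'$ and $u$ in the $k$-th block. We have $t^+_{uw}x=0$ unless $w$ lies in the same block, so $c_{M,V}$ acts on this vector as the braiding of the block. Now apply Lemma \ref{lem:c}. The terms indexed by earlier blocks lie in $\Ind(M'\otimes V_{<k})$. The other terms give $G_k$ times the formula of Lemma \ref{lem:c} for the $k$-th block.
\end{proof}

\subsection{Normal forms}\label{subsec:normal}
For $\sigma=\sigma_0$, the algebra $Z$ is the Frobenius center of the subalgebra $U_q(\gl_m)\otimes U_{q^{-1}}(\gl_n)$. In particular it is closed under the Poisson bracket given by specialization, so $(U,Z)$ is a Poisson order \cite[\S2.1]{AAY}. De Concini, Kac and Procesi \cite{DKP} construct a map
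\[
\varkappa:\MaxSpec Z\to GL_m\times GL_n
\]
with the following properties. (They treat $SL$; passing to $GL$ adds a central torus.)
\begin{enumerate}[leftmargin=*,label=\rm{(K\arabic*)}]
\item\label{K1} The map $\varkappa$ is a Galois covering of the big cell. Its deck transformations come from automorphisms of $U$ that change the signs of generators.
\item\label{K2} The symplectic leaves are the connected components of the preimages of the conjugacy classes.
\item\label{K3} For triangular $z$, the matrix $\varkappa(z)$ is triangular with diagonal entries $z(K_u^{2\ell})$. Up to units of $Z^0$, its other entries are homogeneous generators of $Z^-$, the $(w,u)$-entry having the degree of $F_{wu}^\ell$.
\end{enumerate}
We transport $\varkappa$ to all $U^\sigma$ by \ref{U3}. Property \ref{K3} remains valid.

\begin{proposition}\label{prop:leaf}
Up to isomorphism, the algebra $\hopf_z$ depends only on the conjugacy class of $\varkappa(z)$.
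\end{proposition}
\begin{proof}
The fibres of a Poisson order are isomorphic along a symplectic leaf \cite{BG}; see \cite[Theorem 2.3]{AAY}. A conjugacy class meets the big cell in a connected set. By \ref{K1} and \ref{K2}, automorphisms of $U$ permute transitively the leaves above it.
\end{proof}

Let $\pi$ be a shape. Its \emph{boxes} are the pairs $(i,k)$ with $k\le k_i$. The box $(i,k)$ lies in \emph{column} $k$ and has the parity of the row $i$. Order the boxes first by $k$ and then by $i$. This identifies them with $\I_N$, where $N=\sum k_i$, and defines a parity sequence. Let $z_\pi$ be the triangular character with $z_\pi(K_u^\ell)=1$ and, for $u<w$ of equal parity,
\begin{equation}\label{eq:zpi}
z_\pi(t_{wu}^\ell)=\begin{cases}1,&\text{if }u=(i,k)\text{ and }w=(i,k+1)\text{ for some }i,k,\\0,&\text{otherwise.}\end{cases}
\end{equation}
By \ref{K3}, the entry of $\varkappa(z_\pi)$ at a pair of boxes vanishes if they lie in different rows. It is nonzero, on the appropriate side of the diagonal, if they are adjacent in a row. So $\varkappa(z_\pi)$ is unipotent of shape $\pi$. Twisting by an automorphism $K_u\mapsto cK_u$, $c\in\C^\times$, moves the eigenvalue to any prescribed $\zeta$.

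For a general class, concatenate these data over the eigenvalues, and let $z$ vanish on the $t_{wu}^\ell$ that join different eigenvalues. We call the resulting pair $(\sigma,z)$ a \emph{normal form} of the class.

\section{The crystal of simple modules}\label{sec:crystal}
In this section $\sigma$ is arbitrary and $z$ is triangular. We prove that the crystal of simple $\hopf_z$-modules is connected, and we reduce to the case of one eigenvalue.

\subsection{The categorical action}
Let $\lambda=(\lambda_u)$ satisfy $\lambda_u^\ell=z(K_u^\ell)$. The baby Verma module $\Delta(\lambda)$ is induced from the character $K_u\mapsto\lambda_u$, with blocks of size one. Since $z$ is triangular, every simple module is a quotient of some $\Delta(\lambda)$, up to parity.

Let $\lambda\pm u$ be obtained by multiplying $\lambda_u$ by $q_u^{\pm1}$. By Lemma \ref{lem:ind}, $\Delta(\lambda)\otimes V$ has a filtration with factors $\Delta(\lambda+u)$, up to parity, on which $X$ acts by
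\[
x_u(\lambda)=\lambda_u^2\prod_{u'<u}q_{u'}^{-2}.
\]
So the eigenvalues of $X$ form the set $I$ of all $\ell$-th roots of the numbers $z(K_u^{2\ell})$. The arrows $i\to q^2i$ make $I$ a union of $\ell$-cycles. Let $\g$ be the corresponding sum of derived affine Lie algebras $\widehat{\fsl}_\ell$.

Put $\sF=-\otimes V$ and $\sE=-\otimes V^*$. The operators $X$ and $T$ and the invertible braiding of $V$ with $V^*$ define an action of the quantum Heisenberg category of central charge $0$ on $\hopf_z$-modules, exactly as for $\gl_n$ in \cite[\S5]{BSW1}. By \cite[Theorem A]{BSW2}, such an action on a locally finite abelian category is a categorical action of $\g$. Its functors $\sF_i$, $i\in I$, are the generalized eigenspaces of $X$ on $\sF$, with biadjoints $\sE_i$. Its weight subcategories are defined by the eigenvalues of the bubbles, which here are central elements of $U$ of degree zero. In particular, the complexified Grothendieck group is an integrable $\g$-module.

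For a simple module $L$, let $\varphi_i(L)$ and $\varepsilon_i(L)$ be the largest powers of $\sF_i$ and $\sE_i$ that do not kill $L$. Suppose that $\varphi=\varphi_i(L)>0$. By \cite[Proposition 5.20]{CR}:
\begin{enumerate}[leftmargin=*,label=\rm{(C\arabic*)}]
\item\label{C1} The head and the socle of $\sF_iL$ are isomorphic to a simple module $\tf_iL$, and $\End(\sF_iL)=\C[X]/(X-i)^\varphi$.
\item\label{C2} The module $\tf_iL$ occurs $\varphi$ times in $\sF_iL$, and $\sF_i^{\varphi-1}$ kills all other composition factors.
\item\label{C3} The module $\sF_i^\varphi L$ is a sum of $\varphi!$ copies of $\tf_i^\varphi L$.
\end{enumerate}
The same holds for $\sE_i$ and $\tilde e_i$, and $\tilde e_i\tf_iL\simeq L$. The map from the head of $\sF_iL$ to its socle is killed by $X-i$. So \ref{C1} gives
\begin{equation}\label{eq:top}
\tf_iL=(X-i)^{\varphi-1}\,\sF_iL .
\end{equation}

\subsection{Extremal modules}
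Give $\Z^I$ the orthonormal basis $(\mathbf e_i)$, and put $\alpha_i=\mathbf e_i-\mathbf e_{q^2i}$ and
\[
\wt\lambda=\sum_{u\text{ even}}\mathbf e_{x_u(\lambda)}-\sum_{u\text{ odd}}\mathbf e_{q^2x_u(\lambda)}.
\]
The bubbles act by scalars on $\Delta(\lambda)$, so it lies in one weight subcategory. The $\alpha_i$ are distinct, so $\Delta(\lambda-u)$ belongs to $\sE_i\Delta(\lambda)$ exactly when $i=x_u(\lambda-u)$. Hence the commutator of $\sE_i$ and $\sF_i$ multiplies the class of $\Delta(\lambda)$ by $(\wt\lambda,\alpha_i)$. Every composition factor $L$ of $\Delta(\lambda)$ therefore satisfies
\[
\varphi_i(L)-\varepsilon_i(L)=(\wt\lambda,\alpha_i).
\]
The sum of the coordinates of $\wt\lambda$ over each cycle is fixed by $z$. So $\wt L:=\wt\lambda$ is well defined.

We call $\lambda$, $\wt\lambda$ and $\Delta(\lambda)$ \emph{extremal} if the norm of $\wt\lambda$ is as large as possible. This means that, on each cycle, the even indices contribute to a single vertex and the odd indices to a single different vertex. The Weyl group permutes the extremal weights transitively. An extremal weight determines all the $x_u(\lambda)$. Since $\ell$ is odd, it determines $\lambda$.

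\begin{lemma}\label{lem:St}
If $\lambda$ is extremal, then $\Delta(\lambda)$ is simple, also as an ungraded module. Up to parity it is the only simple module of its weight.
\end{lemma}
\begin{proof}
Let the restriction of $z$ to $Z^-$ vary. Simplicity of $\Delta(\lambda)$ is an open condition, invariant under the torus of the grading. This torus contracts $\MaxSpec Z^-$ to the counit. So we may assume that $z$ is the counit on $Z^-$. Then $\Delta(\lambda)$ is $\Z^N$-graded, and it suffices to prove that it is simple as a graded module.

Its graded composition factors are highest weight modules of weight $\wt\lambda$. So they all have highest weight $\lambda$, and they are shifts of the head by elements of $\ell\Z^N$. The graded character of $\Delta(\lambda)$, a Laurent polynomial in $y_1,\dots,y_N$, is thus the character of the head times some $f(y_1^\ell,\dots,y_N^\ell)$.

By the PBW theorem, the zero set of this character is the union of the divisors $y_u=\omega y_w$, $u<w$. Here $\omega=-1$ if the parities of $u$ and $w$ differ, and otherwise $\omega$ runs over the $\ell$-th roots of unity different from $1$. None of these divisors has all its translates by $\ell$-torsion points in the union. The zero set of $f$ is stable under such translations, so it is empty. Hence $f$ is a monomial, and its coefficient is $1$ because the highest weight space is a line.

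The second assertion follows because $\wt\lambda$ determines $\lambda$.
\end{proof}

\subsection{Connectedness}

\begin{theorem}\label{thm:conn}
Let $L$ and $L'$ be simple $\hopf_z$-modules. Then $L'$ or $\Pi L'$ is obtained from $L$ by a sequence of operators $\tf_i$.
\end{theorem}
\begin{proof}
Consider the finite graph with edges $L\to\tf_iL$. Give such an edge the positive weight $\varphi_i(L)(\varepsilon_i(L)+1)$. The total weight leaving a vertex is $\sum_i\varphi_i(\varepsilon_i+1)$, and the total weight entering it is $\sum_i(\varphi_i+1)\varepsilon_i$. These agree because $\sum_i\alpha_i=0$. So a set of vertices that no edge leaves is entered by no edge, and every connected component is strongly connected.

The set of weights of a component is invariant under the Weyl group. By Lemma \ref{lem:St}, it remains to show that every component contains a module of extremal weight.

Let $L$ have maximal norm in its component. For each $i$, one of $\varepsilon_i(L)$ and $\varphi_i(L)$ vanishes, since one of $\wt L\pm\alpha_i$ is longer than $\wt L$. By \ref{C3}, the Tits lifts of the simple reflections permute, up to sign, the classes of such modules. Hence $[L]$ is killed by every real root vector of $\g$ whose root $\gamma$ satisfies $(\wt L,\gamma)\ge0$.

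The action has level zero, so it factors through a loop algebra $\bar\g[t^{\pm1}]$. Choose a Borel subalgebra of $\bar\g$ for which $\wt L$ is dominant, with nilradical $\bar\fn$. Then $\bar\fn[t^{\pm1}]$ kills $[L]$. So all weights of $U(\g)[L]$ are at most $\wt L$ in the dominance order. By Weyl group invariance, none of them is longer than $\wt L$.

It now suffices to find an extremal module in some $L\otimes V^{\otimes r}$. We claim that for each $u$ some $V^{\otimes r}$ contains a homogeneous vector, killed by all the $E_w$, whose tensors involve $v_u$ exactly once and no $v_w$ with $w>u$. For $u=1$ take $v_1$. For $u>1$, let $W$ be the span of the basis tensors of this kind, so $\dim W=r(u-1)^{r-1}$. The algebra $U^+$ maps $W$ into $W\oplus W'$, where $W'$ is spanned by the $(u-1)^r$ tensors in $v_1,\dots,v_{u-1}$. It acts through a quotient whose dimension $d$ is finite and independent of $r$. So the graded submodule $\{x\in W:U^+x\subset W\}$ has codimension at most $d(u-1)^r$ in $W$. It is nonzero for large $r$, and the claim follows.

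The degrees of these vectors generate $(\Z/\ell)^N$. Tensoring a highest weight vector of $L$ with them, we obtain highest weight vectors of every possible weight $\lambda$, including the extremal ones.
\end{proof}

\begin{corollary}\label{cor:typeM}
Forgetting the grading is a bijection from the simple $\hopf_z$-supermodules up to parity to the simple ungraded $\hopf_z$-modules.
\end{corollary}
\begin{proof}
It suffices to show that $L\not\simeq\Pi L$ for every simple $L$. The operators $\tf_i$ commute with $\Pi$. By Theorem \ref{thm:conn} we may assume that $L$ is extremal, and then Lemma \ref{lem:St} applies.
\end{proof}

From now on we identify $L$ with $\Pi L$. For ordinary quantum groups, the next result is the reduction theorem of De Concini and Kac \cite{DK2}.

\begin{proposition}\label{prop:levi}
Suppose that $z(K_u^{2\ell})$ is constant on each block and takes distinct values on distinct blocks. Then $\Ind$ is a bijection from the simple $U_\fl$-modules with central character $z$ to the simple $\hopf_z$-modules.
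\end{proposition}
\begin{proof}
By Corollary \ref{cor:typeM}, the simple $U_\fl$-modules are outer tensor products. Each $i\in I$ belongs to one block $k$. By Lemma \ref{lem:ind}, $\Ind$ intertwines the functor $\sF_{i/G_k}$ of that block with $\sF_i$, and $G_kX^{(k)}$ with $X$. By \eqref{eq:top}, if $M'$ and $\Ind M'$ are simple, then $\Ind(\tf_{i/G_k}M')=\tf_i\Ind M'$.

Induction is a bijection on extremal modules. By Theorem \ref{thm:conn}, it therefore preserves simplicity and reaches every simple module. Suppose that $\Ind M'\simeq\Ind M''$, and apply a sequence of operators taking $M'$ to an extremal module. It takes $M''$ to a simple module of the same weight, hence to the same module. The operators are injective, so $M'\simeq M''$.
\end{proof}

\section{Small modules and Schur--Weyl duality}\label{sec:SW}
In this section we prove Theorem \ref{thm:B}. We fix a shape $\pi$ and put $z=z_\pi$. The blocks of \S\ref{subsec:ind} are the columns of $\pi$.

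\subsection{The signed cyclotomic tensor space}\label{subsec:tensor}
Let $\Gamma\subset V$ be spanned by the vectors $\gamma_i=v_{(i,k_i)}$ at the ends of the rows. They occur in $V$ in the order of $i$. For a word $\bj\in\I_a^r$, put $\gamma_\bj=\gamma_{j_1}\otimes\dots\otimes\gamma_{j_r}$. Define
\[
\tM_r=H_r\otimes_{H_r^f}\Gamma^{\otimes r}=\bigoplus_\bj P\gamma_\bj,\qquad
\cK_r=\bigoplus_\bj P\,(X_1-1)^{k_{j_1}}\gamma_\bj,\qquad
\M_r=\tM_r/H_r\cK_r,
\]
with $\M_0=\C$. The \emph{weight} of $\bj$ is the composition $\mu$ of $r$ that counts its letters. It gives decompositions $\tM_r=\bigoplus\tM_\mu$, $\cK_r=\bigoplus\cK_\mu$ and $\M_r=\bigoplus\M_\mu$.

Let $\bi_\mu$ be the weakly increasing word of weight $\mu$, and put $m_\mu=\gamma_{\bi_\mu}$. An element of an $H_r$-module is \emph{$\mu$-semi-invariant} if, whenever the letters $t$ and $t+1$ of $\bi_\mu$ are the same row, $T_t$ acts on it by $q$ for an even row and by $-q^{-1}$ for an odd row. The module $\tM_\mu$ is generated by $m_\mu$, subject only to semi-invariance.

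We identify $\tM_r\otimes\tM_s$ with $\tM_{r+s}$. This induces maps $\M_r\otimes\tM_s\to\M_{r+s}$. A \emph{box monomial} is an element $X^\ba\gamma_\bj$ with $0\le a_t<k_{j_t}$ for all $t$. There are $N^s$ of them in $\tM_s$. Let $B_s$ be the $H_s^f$-submodule generated by the box monomials with $a_1\ge\dots\ge a_s$. It is graded by the degree in the $X_t$.

\begin{lemma}\label{lem:span}
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item In each degree, the dimension of $B_s$ is at most the number of box monomials.
\item The map $\M_r\otimes B_s\to\M_{r+s}$ is onto. For $r=0$, a polynomial element of degree at most $d$ is congruent to an element of $B_s$ of degree at most $d$.
\end{enumerate}
In particular $\dim\M_r\le N^r$.
\end{lemma}
\begin{proof}
(a) Fix a decreasing $\ba$, with stabilizer $\fS_\ba$. The Hecke algebra of $\fS_\ba$ commutes with $X^\ba$ and preserves the span of the allowed $\gamma_\bj$. So these monomials generate a module whose dimension is at most $[\fS_s:\fS_\ba]$ times their number. This is the number of box monomials whose exponent is a permutation of $\ba$.

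(b) Let $H_s^+$ be the subalgebra generated by $H_s^f$ and the $X_t$. By \eqref{eq:bern}, it is the sum of the spaces $H_s^fX^\ba H_s^f$ with $a_1\ge\dots\ge a_s\ge0$. Let $\ba$ be decreasing, and suppose that $a_t\ge k:=k_{j_t}$ for some $t$. Then $X^\ba$ is divisible by $(X_1\cdots X_t)^k$, which commutes with $H_t^f$. Hence
\begin{equation}\label{eq:red1}
X^\ba\gamma_\bj\in H_s^+\,X_1^k\gamma_{\bj'},
\end{equation}
where $\bj'$ is a rearrangement of $\bj$ that begins with $j_t$.

Next, \eqref{eq:bern} shows that $T_r\cdots T_1(X_1-1)^k$ equals $X_{r+1}^kT_r^{-1}\cdots T_1^{-1}$ plus terms of lower degree in $X_{r+1}$. By \eqref{eq:T}, the operator $T_r^{-1}\cdots T_1^{-1}$ maps $\Gamma_{\ge j}\otimes\Gamma^{\otimes r}$ onto $\Gamma^{\otimes r}\otimes\Gamma_{\ge j}$ for all $j$. So the defining relations give, in $\M_{r+1}$,
\begin{equation}\label{eq:red2}
\M_r\otimes X^{k_j}\gamma_j\subset\sum_{0\le b<k_j}\M_r\otimes X^b\Gamma+\sum_{j'>j}\M_r\otimes X^{k_j}\gamma_{j'} .
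\end{equation}
Use \eqref{eq:red1} and \eqref{eq:red2}, by induction on the degree in the last $s$ variables and then by descending induction on the sum of the last $s$ letters. It follows that $\M_r\otimes H_s^+\Gamma^{\otimes s}$ and $\M_r\otimes B_s$ have the same image, and the rewriting does not raise degrees.

This image is stable under the invertible operators $X_t$. It is finite-dimensional, first for $r=0$ and hence for all $r$. So it is stable under the $X_t^{-1}$ and equals $\M_{r+s}$.
\end{proof}

\subsection{The module $L_\pi$}
Let $\chi$ be the one-dimensional $U_\fl$-module on which $K_u$, for $u$ in column $k$, acts by the $\ell$-th root of unity with square $G_k^{-1}$. Put $L_\pi=\Ind\chi$. Counting the roots outside the columns gives $\dim L_\pi=d_\pi$. By Lemma \ref{lem:ind},
\begin{equation}\label{eq:kill}
(X-1)^k\ \text{ kills }\ \Ind(\chi\otimes V_{\le k}).
\end{equation}

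Let $A$ and $A_\fl$ be the images in $\hopf_z$ of $U^{\leqslant}=U^-U^0$ and of $U^{\leqslant}\cap U_\fl$. Since $z$ is the counit on $Z\cap U_\fl$, the algebra $A_\fl$ is a Hopf superalgebra. The Hopf projection $U^{\leqslant}\to A_\fl$ that kills the entries $t_{wu}$ outside the diagonal blocks makes $A$ a right Hopf module over $A_\fl$. So $A=Y\otimes A_\fl$, where $Y$ is the subalgebra of coinvariants. Consequently
\begin{equation}\label{eq:Y}
L_\pi\otimes V^{\otimes r}=\Ind(\chi\otimes V^{\otimes r})=Y\otimes V^{\otimes r}.
\end{equation}
Here $H_r$ commutes with left multiplication by $Y$, and $H_r^f$ acts on the second factor.

Write $(t_{wu})=\mathbf y\,\mathbf d$, where $\mathbf d$ is the block diagonal part of $(t_{wu})$. The formula for $\Delta(t_{wu})$ shows that the entries $y_{wu}$ of $\mathbf y$ lie in $Y$. The diagonal blocks of $\mathbf y$ are identity matrices.

\begin{lemma}\label{lem:Y}
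\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item The entries $y_{wu}$ for which the columns of $w$ and $u$ differ by at least $2$ lie in a nilpotent ideal $J$ of $Y$.
\item For each $k$, the square matrix $(y_{(i,k+1),(i',k)})$, indexed by the rows $i,i'$ of length greater than $k$, is invertible over $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Order the corresponding entries $t_{wu}$ by decreasing $w-u$. By \eqref{eq:RTT}, each is normal in $A$ modulo the preceding ones. Each is nilpotent, by \eqref{eq:zpi} or because it is odd. So they generate a nilpotent ideal of $A$. Let $J$ be its intersection with $Y$.

(b) Consider first the matrix $(t_{(i,k+1),(i',k)})$ and the subalgebra generated by its entries. Order the off-diagonal entries by decreasing distance from the diagonal. As in (a), they generate a nilpotent ideal of this subalgebra. The diagonal entries are units by \eqref{eq:zpi}, so the matrix is invertible.

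The boxes $(i',k)$ in question are the last boxes of column $k$. So this matrix is the matrix of the statement times a triangular corner of $\mathbf d$, which is invertible. Thus the matrix of the statement is invertible over $A$, and hence over the finite-dimensional subalgebra $Y$.
\end{proof}

\begin{theorem}\label{thm:tensor}
The inclusion $\Gamma^{\otimes r}\subset V^{\otimes r}$ extends to an isomorphism of $H_r$-modules $Y\otimes\M_r\simeq L_\pi\otimes V^{\otimes r}$. In particular $\dim\M_r=N^r$.
\end{theorem}
\begin{proof}
The map exists by \eqref{eq:kill}. By Lemma \ref{lem:span} it suffices to prove that it is onto. Let $C$ be the sum of its image and $J\otimes V^{\otimes r}$. This space is stable under $Y$ and $H_r$. Since $J$ is nilpotent, it suffices to show that $C$ contains all basis tensors of $V^{\otimes r}$.

Put $\rho=X_r(T_1\cdots T_{r-1})^{-1}$ and $M=L_\pi\otimes V^{\otimes(r-1)}$. By the hexagon identity, $\rho=c_{V,M}(c_{L_\pi,V}\otimes1)$. Let $x\in V^{\otimes(r-1)}$ be a basis tensor. Substitute $(t_{wu})=\mathbf y\mathbf d$ in Lemma \ref{lem:c}. In the coordinates \eqref{eq:Y} we obtain
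\begin{equation}\label{eq:rho}
\rho(1\otimes v_w\otimes x)=\chi(K_w)\sum_u\pm\,y_{wu}\otimes\vartheta(v_u\otimes x).
\end{equation}
By Lemma \ref{lem:c} for the column $k$ of $u$, the map $\vartheta$ is a nonzero multiple of the braiding of $V_k$ with $V^{\otimes(r-1)}$ for the quantum supergroup of that column.

This braiding moves the first factor to the right one step at a time. It uses $T$ to cross a factor from the same column, and the signed flip otherwise. By \eqref{eq:T}, the signed flip of two different columns is $T$ or $T^{-1}$. So $\vartheta(v_u\otimes x)$ is obtained from $v_u\otimes x$ by a unit of $H_r^f$. In particular, one of them lies in $C$ if and only if the other does.

We argue by descending induction on the sum of the columns of the factors of a basis tensor, and then by induction on the number of its factors outside $\Gamma$. If there are no such factors, the tensor lies in $C$. Otherwise, using $H_r^f$, we may assume that it is $v_{(i,k)}\otimes x$ with $k<k_i$.

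For every row $i'$ of length greater than $k$, the tensor $v_{(i',k+1)}\otimes x$ lies in $C$. Apply \eqref{eq:rho} to it. The terms with $u$ in column $k+1$ lie in $C$ by the first induction. Those with $u$ in a column before $k$ lie in $J\otimes V^{\otimes r}$. Those with $u$ in column $k$ and $v_u\in\Gamma$ lie in $C$ by the second induction. Therefore
\[
\sum_{i'':\ k_{i''}>k}\pm\,y_{(i',k+1),(i'',k)}\otimes\vartheta(v_{(i'',k)}\otimes x)\in C
\]
for all such $i'$. Lemma \ref{lem:Y}(b) now gives $\vartheta(v_{(i,k)}\otimes x)\in C$.
\end{proof}

\begin{corollary}\label{cor:basis}
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item The map $\M_r\otimes B_s\to\M_{r+s}$ is an isomorphism of $H_r\otimes H_s^f$-modules. The box monomials of degree at most $d$ form a basis of the image in $\M_r$ of the polynomial elements of degree at most $d$.
\item For $1\le t\le r$, the largest $H_t^f$-submodule of $Y\otimes V^{\otimes r}$ killed by $(X_1-1)^k$ is $Y\otimes V_{\le k}^{\otimes t}\otimes V^{\otimes(r-t)}$.
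\end{enumerate}
\end{corollary}
\begin{proof}
(a) The first assertion follows from Lemma \ref{lem:span} by comparing dimensions. The case $s=1$ shows that the box monomials form a basis of $\M_r$. The assertion on degrees then follows from Lemma \ref{lem:span}.

(b) The kernel of $(X-1)^k$ on $\M_1$ has dimension $\sum_i\min(k,k_i)=\dim V_{\le k}$. So \eqref{eq:kill} describes the whole kernel, which is the case $t=1$. The matrix of $T$ in the tensor basis is symmetric. Hence the orthogonal complement of an $H_t^f$-submodule of $V_{\le k}\otimes V^{\otimes(t-1)}$ is a submodule containing $V_{>k}\otimes V^{\otimes(t-1)}$. It therefore contains every basis tensor with a factor in $V_{>k}$.
\end{proof}

\subsection{The duality}
The commutant of $H_r$ on $L_\pi\otimes V^{\otimes r}$ is $\End(Y)\otimes S_r$, and it contains the image of $\hopf_z$. We call a subquotient \emph{stable} if it is a subquotient for the commutant. The stable subquotients are the spaces $Y\otimes D$, with $D$ a subquotient of the $S_r$-module $\M_r$.

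If $M$ is stable in degree $r$, then $M\otimes V$ is stable in degree $r+1$. Indeed, it is a subquotient for the larger algebra $\End_{H_r}(L_\pi\otimes V^{\otimes r})\otimes\End V$. The commutant commutes with $X_{r+1}$, so \eqref{eq:top} gives:
\begin{equation}\label{eq:stable}
\text{if a simple module $L$ is stable, then so is $\tf_iL$.}
\end{equation}

\begin{theorem}\label{thm:duality}
The module $L_\pi$ is simple. Every simple $\hopf_z$-module is isomorphic to $Y\otimes D$ for some $r$ and some simple $S_r$-submodule $D\subset\M_r$.
\end{theorem}
\begin{proof}
We first find one stable simple module. Filter $Y\otimes V^{\otimes r}$ by the sum of the columns of the factors. By Corollary \ref{cor:basis}(b), the spaces $Y\otimes V_{\le c_1}\otimes\dots\otimes V_{\le c_r}$ with $c_1\le\dots\le c_r$ are intersections of stable subspaces. The terms of the filtration are sums of their translates by $H_r^f$, so they are stable.

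Call a simple $U_\fl$-module $M'$ \emph{good} if it is a subquotient of one layer of the filtration of some $\chi\otimes V^{\otimes r}$, in such a way that $\Ind M'$ is stable. The module $\chi$ is good. Let $M'$ be good. The filtration in degree $r+1$ induces on $(\Ind M')\otimes V$ the filtration by the submodules $\Ind(M'\otimes V_{\le k})$. So $\Ind(M'\otimes V_k)$ is a stable subquotient of one layer. By Lemma \ref{lem:ind} and \eqref{eq:top}, the crystal operators of the $k$-th column take $M'$ to good modules or to zero.

By Theorem \ref{thm:conn}, applied to each column, every simple $U_\fl$-module with central character $z$ is good. An extremal $\lambda$ restricts to an extremal character on each column. By Lemma \ref{lem:St}, $\Delta(\lambda)$ is therefore induced from a good module. It is a stable simple module.

By \eqref{eq:stable} and Theorem \ref{thm:conn}, all simple modules are stable. Their dimensions are thus divisible by $\dim Y=\dim L_\pi$, and so $L_\pi$ is simple. Starting again from $L_\pi$, formula \eqref{eq:top} realizes every simple module as a stable submodule $Y\otimes D$. A proper $S_r$-submodule of $D$ would give a proper $\hopf_z$-submodule, so $D$ is simple.
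\end{proof}

\section{Convolution algebras}\label{sec:conv}
In this section we prove Theorem \ref{thm:C}. For the sake of an induction, the weights $\mu,\nu$ of size $r$ may belong to different shapes, with rows of length at most $l$. We write $\bi=\bi_\mu$, and $P_\mu$ for the invariants in $P$ of the Young subgroup $\fS_\mu$.

\subsection{Intertwiners}
Let $\cO$ be the localization of $P$ at the elements $X_t-X_{t'}$ and $X_t-q^2X_{t'}$, $t\ne t'$. The intertwiners
\[
\tau_t=T_t-\frac{q-q^{-1}}{1-X_t/X_{t+1}}
\]
satisfy the braid relations and $\tau_tf=s_t(f)\tau_t$. For a word $\bj$ of weight $\nu$, write $\gamma_\bj=\pm T_dm_\nu$ with $d$ of minimal length, and put $\xi_\bj=\pm\tau_dm_\nu$ with the same sign.

The $\xi_\bj$ and the $\gamma_\bj$ are $\cO$-bases of $\cO\otimes_P\tM_\nu$. The transition matrix is unitriangular for the Bruhat order, whose least element is $\bi_\nu$. We shall use that
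\begin{equation}\label{eq:bruhat}
\bj'\le\bj\quad\text{implies}\quad j'_t\le\max(j_1,\dots,j_t)\ \text{ for all }t.
\end{equation}

\subsection{The convolution algebra}
Let $G=GL_r$. The group $G\times\C^\times$ acts on $\cE=\gl_r\oplus(\C^r)^{\oplus l}$, with $\C^\times$ scaling $\gl_r$. For a word $\bj$, let $\fp_\bj$ be the parabolic subalgebra spanned by the matrix units $e_{tt'}$ with $j_t\le j_{t'}$, and let $G_\bj\subset G$ be its group. Let $\cE_\bj\subset\cE$ be the $G_\bj$-stable subspace spanned by
\begin{itemize}[leftmargin=*]\renewcommand{\labelitemi}{$\circ$}
\item the $e_{tt'}$ such that $j_t<j_{t'}$, or $j_t=j_{t'}$ is an even row;
\item the $t$-th basis vector of the $k$-th copy of $\C^r$, whenever $k_{j_t}<k$.
\end{itemize}
Put $\widetilde\cE_\mu=G\times^{G_\bi}\cE_\bi$ and
\[
\cA_{\mu\nu}=K^{G\times\C^\times}(\widetilde\cE_\mu\times_\cE\widetilde\cE_\nu)\otimes_{R(\C^\times)}\C,
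\]
where the scaling character is specialized to $q^2$. Thus $e_{tt'}$ has weight $q^2X_t/X_{t'}$ in $\cE$.

Convolution \cite[\S5.2]{CG} composes these spaces and lets $\phi\in\cA_{\mu\nu}$ act as a map $P_\nu\to P_\mu$. By the localization formula,
\[
\phi(f)=\sum_\bj c_\bj\,f^\bj .
\]
Here $\bj$ runs over the words of weight $\nu$, the $c_\bj$ are rational functions, and $f^\bj$ is $f$ with the variables $X_t$, $j_t=i$, substituted in its $i$-th group. Let $\eu(W)=\prod(1-w^{-1})$, over the weights $w$ of $W$, and put
\[
e(\bi,\bj)=\frac{\eu(\cE_\bi/\cE_\bi\cap\cE_\bj)}{\eu(\fp_\bi/\fp_\bi\cap\fp_\bj)},\qquad
p(\bi,\bj)=\prod_t(X_t-1)^{(k_{j_t}-k_{i_t})_+}.
\]
Up to a unit, $p(\bi,\bj)$ is the contribution of $(\C^r)^{\oplus l}$ to $e(\bi,\bj)$. We need two standard properties.

\begin{enumerate}[leftmargin=*,label=\rm{(L\arabic*)}]
\item\label{L1} The fibre product is stratified by the relative position of the two flags, that is, by the $\fS_\mu$-orbits of words $\bj$. Each stratum is a vector bundle with fibre $\cE_\bi\cap\cE_\bj$ over a $G$-orbit. Call $\dim\fp_\bi/(\fp_\bi\cap\fp_\bj)$ its \emph{length}, and filter $\cA_{\mu\nu}$ by length. By the cellular fibration lemma \cite[\S5.5]{CG}, the stratum of $\bj$ contributes the ring $P_{\bi,\bj}$ of invariants of the common stabilizer of $\bi$ and $\bj$. A class with top component $f\in P_{\bi,\bj}$ has $c_\bj=f\,e(\bi,\bj)$, and its coefficients of greater length vanish. In particular the action is faithful.
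\item\label{L2} For every $\phi$ and $\bj$ we have $c_\bj\in\cO\,p(\bi,\bj)$. Indeed, over the fixed pair of flags $(\bi,\bj)$, the class restricts to a class on $\cE_\bi$ supported on $\cE_\bi\cap\cE_\bj$.
\end{enumerate}

Let $0$ denote the weight $(1,\dots,1)$ of the shape with $r$ odd rows of length $l$, and also its increasing word. Its subspace of $\cE$ is the algebra $\fn$ of strictly upper triangular matrices. By the theorem of Kazhdan--Lusztig and Ginzburg \cite[Chapter 7]{CG}, $\cA_{00}$ is $H_r$ in its polynomial representation. In our normalization $\tau_t$ acts as
\[
\frac{q^{-1}-qX_t/X_{t+1}}{1-X_t/X_{t+1}}\,s_t .
\]

The closed stratum gives an element $\iota_\nu\in\cA_{0\nu}$ that acts as multiplication by $\prod(X_{t'}-q^2X_t)$, over the pairs $t<t'$ in the same odd row of $\bi_\nu$. It is $\nu$-semi-invariant, so $m_\nu\mapsto\iota_\nu$ defines a map $\tM_\nu\to\cA_{0\nu}$. The image of $\gamma_\bj$ has top coefficient $e(0,\bj)$, up to a unit of $P$. By \ref{L1} this map is an isomorphism, and we treat it as an identification. Under it, $\xi_\bj$ is the operator $f\mapsto f^\bj$ times a unit of $\cO$.

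Right multiplication now gives a map $\cA_{\mu\nu}\to\Hom_{H_r}(\tM_\mu,\tM_\nu)$.

\begin{proposition}\label{prop:alg}
The map $\phi\mapsto\iota_\mu\phi$ identifies $\cA_{\mu\nu}$ with the set of $\mu$-semi-invariant elements of $\tM_\nu$ that lie in $\bigoplus_\bj\cO\,p(\bi,\bj)\,\xi_\bj$.
\end{proposition}
\begin{proof}
The map is injective and lands in this set, by \ref{L1} and \ref{L2}. Let $x$ belong to the set, and write it as the operator $f\mapsto\iota_\mu(1)\sum c_\bj f^\bj$. Semi-invariance means that $w(c_\bj)=c_{w\bj}$ for $w\in\fS_\mu$.

Choose $\bj$ of maximal length with $c_\bj\ne0$, weakly decreasing along each row of $\bi$. By \ref{L1} and induction on the length, it suffices to show that $f=c_\bj/e(\bi,\bj)$ is a Laurent polynomial. It is invariant under the common stabilizer of $\bi$ and $\bj$.

The word $\bj$ is Bruhat maximal in the support of $x$, so $\iota_\mu(1)c_\bj\in P\,e(0,\bj)$. By the choice of $\bj$, the fractions $e(0,\bj)$ and $e(\bi,\bj)$ have the same denominator. The hypothesis on $x$ excludes poles of $f$ along $X_t=1$. There remain the divisors $X_{t'}=q^2X_t$, which are pairwise distinct because $q^4\ne1$. Write $[\,\cdot\,]$ for the truth value of a statement. The order of the pole along such a divisor is at most
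\[
[e_{tt'}\in\fn\smallsetminus\cE_\bi]+[e_{tt'}\in\cE_\bi\smallsetminus\cE_\bj]-[e_{tt'}\in\fn\smallsetminus\cE_\bj].
\]
This vanishes if $i_t\ne i_{t'}$. It also vanishes if $i_t=i_{t'}$ and $j_t\ne j_{t'}$, because then $e_{tt'}\in\cE_\bj$ exactly when $t>t'$.

Finally, let $i_t=i_{t'}$ and $j_t=j_{t'}$. For $t<t'$ the bound is positive only if $i_t$ is odd and $j_t$ is even. For $t>t'$ it is positive only if $i_t$ is even and $j_t$ is odd. But $f$ is symmetric in $X_t$ and $X_{t'}$, so a pole along one of the two divisors would force a pole along the other. Hence $f$ has no poles.
\end{proof}

\subsection{The commutant}

\begin{theorem}\label{thm:onto}
Every $\phi\in\cA_{\mu\nu}$ maps $\cK_\mu$ into $\cK_\nu$. The resulting map $\cA_{\mu\nu}\to\Hom_{H_r}(\M_\mu,\M_\nu)$ is onto.
\end{theorem}
\begin{proof}
By \eqref{eq:bruhat} with $t=1$, we have $\cK_\nu=\tM_\nu\cap\bigoplus_\bj\cO(X_1-1)^{k_{j_1}}\xi_\bj$. By \ref{L2}, $\phi$ maps each $\xi_\bh$ into $\bigoplus_\bj\cO\,p(\bh,\bj)\xi_\bj$. The first assertion follows.

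For the second, discard the rows not used by $\mu$ and $\nu$. Let $\pi$ be the shape of $\nu$ and $k$ its largest length. We use induction on $r$ and then on $k$. Let $\phi:\M_\mu\to\M_\nu$ be a homomorphism.

\smallbreak
\emph{Case 1: the last row of $\mu$ has length at least $k$.} Suppose that this row occurs $s$ times in $\bi$, and let $\mu'$ be obtained by deleting it. By Corollary \ref{cor:basis}(a), $\phi(m_\mu)$ is a sum of terms $\phi'(m_{\mu'})\otimes b$. Here $\phi':\M_{\mu'}\to\M_{\nu'}$ is a homomorphism, and $b\in B_s$ is semi-invariant of weight $\nu-\nu'$. By induction, $\phi'(m_{\mu'})$ lifts to some $x'\in\tM_{\nu'}$ as in Proposition \ref{prop:alg}.

The element $x'\otimes b\in\tM_\nu$ is $\mu$-semi-invariant. We check the divisibility condition of Proposition \ref{prop:alg}. It is vacuous at the last $s$ positions. For the other positions it suffices to know that $\xi_{\bj'}\otimes\gamma_{\bj''}$ is an $\cO$-combination of the $\xi_\bj$ with $j_t\le j'_t$ for $t\le r-s$. For increasing $\bj'$ this is \eqref{eq:bruhat}. The general case follows by applying intertwiners in the first $r-s$ positions. So $x'\otimes b$ comes from $\cA_{\mu\nu}$.

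\smallbreak
\emph{Case 2: all rows of $\mu$ are shorter than $k$.} Let $\pi^-$ be obtained from $\pi$ by shortening the rows of length $k$ by one, and let $\nu^-$ be $\nu$ regarded as a weight of $\pi^-$. Suppose that the rows of length $k$ occupy the last $s$ positions of $\bi_\nu$. By Proposition \ref{prop:alg}, there is $\psi\in\cA_{\nu^-\nu}$ with $m_{\nu^-}\mapsto\prod_{t>r-s}(X_t-1)\,m_\nu$. Summing over all weights of $\pi$, we get $\psi:\M_r(\pi^-)\to\M_r(\pi)$.

We claim that $\psi$ is injective. Write $\gamma_\bj=\pm T_{d_1}T_{d_2}m_\nu$, where $d_2\in\fS_{r-s}\times\fS_s$ and $d_1$ is a shuffle. Let $T'_{d_1}$ be obtained from a reduced expression of $T_{d_1}$ by inverting each factor. Repeated use of $T_t^{-1}X_{t+1}=X_tT_t$ gives
\[
\psi(X^\ba T'_{d_1}T_{d_2}m_{\nu^-})=\pm X^\ba\Big(\prod_{t:\,k_{j_t}=k}X_t\Big)\gamma_\bj+\text{polynomial terms of lower degree}.
\]
As $X^\ba\gamma_\bj$ runs over the box monomials of $\pi^-$, the leading terms are distinct box monomials of $\pi$. By Corollary \ref{cor:basis}(a), the rank of $\psi$ is at least $\dim\M_r(\pi^-)$. This proves the claim.

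The image of $\psi$ is killed by $(X_1-1)^{k-1}$ and has dimension $(\dim V_{<k})^r$. By Corollary \ref{cor:basis}(b), it is the largest submodule of $\M_r(\pi)$ killed by this element. The module $\M_\mu$ is also killed by $(X_1-1)^{k-1}$. So $\phi$ factors through $\psi$, and the induction on $k$ applies.
\end{proof}

\subsection{Simple modules and perverse sheaves}
We return to a single shape $\pi$ and put $\cA=\bigoplus_{\mu,\nu}\cA_{\mu\nu}$. By Theorem \ref{thm:onto}, $S_r$ is a quotient of $\cA^{\rm op}$. The closed strata give subalgebras $P_\mu\subset\cA_{\mu\mu}$.

Let $D$ be a finite-dimensional $\cA$-module, and let $\bb$ have row sums $\mu_i=\sum_cb_{i,c}$. We denote by $D_\bb$ the generalized eigenspace of $P_\mu$ at the point whose $i$-th group of variables takes the value $q^{2c}$ exactly $b_{i,c}$ times. The eigenvalues of the $X_t$ on $\M_r$ are powers of $q^2$, so every $S_r$-module is the sum of its spaces $D_\bb$.

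\begin{theorem}\label{thm:IC}
The simple $\cA$-modules $D$ with $D=\bigoplus D_\bb$ are in bijection with the sheaves $\cG\in\cP(\pi)$ of total dimension $r$. The module attached to $\cG$ has character $\ch\cG$.
\end{theorem}
\begin{proof}
The central subalgebra $P^{\fS_r}$ acts on $D$ through a semisimple element $s\in G$ whose eigenvalues $q^{2c}$ have some multiplicities $\beta_c$. The fixed points of $(s,q^2)$ in $\cE$ form $\cE_\beta$. Its fixed points in $\bigsqcup\widetilde\cE_\mu$ are the varieties of \S\ref{subsec:quiver}.

We apply Ginzburg's theory. For a proper equivariant map from a smooth variety whose fibre square is a cellular fibration, localization and the Riemann--Roch theorem identify the specialized convolution algebra with the Borel--Moore homology of the fixed points \cite[\S\S5.11, 8.1]{CG}. The hypothesis holds by \ref{L1}. This homology is the algebra $\Ext^\bullet(\bigoplus\cL_\bb,\bigoplus\cL_\bb)$. Its simple modules are the multiplicity spaces of the simple summands $\cG$ \cite[Theorems 8.6.7 and 8.6.12]{CG}. The projection to $D_\bb$ corresponds to the identity of $\cL_\bb$, so $\dim D_\bb=[\cL_\bb:\cG]$.
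\end{proof}

Theorems \ref{thm:onto} and \ref{thm:IC} prove Theorem \ref{thm:C}.

\section{Characters and dimensions}\label{sec:char}
In this section we compute the characters $\ch\cG$ and the effect on them of tensoring with $V$. We then prove Theorems \ref{thm:D} and \ref{thm:A}.

\subsection{Highest weights}
Order the weights $\mu$ of $\pi$ lexicographically.

\begin{lemma}\label{lem:hw}
We have $\cA_{\mu\mu}=P_\mu+\sum_{\mu'>\mu}\cA_{\mu\mu'}\cA_{\mu'\mu}$.
\end{lemma}
\begin{proof}
Let $\bj\ne\bi$ have weight $\mu$. By \ref{L1} and induction on the length, it suffices to produce every top component on the stratum of $\bj$ by sums of products through one $\mu'>\mu$.

Let $i$ be the first row that occupies different positions in $\bi$ and $\bj$. Define $\bh$ by $h_t=i$ if $j_t=i$, and $h_t=i_t$ otherwise. Its weight $\mu'$ is greater than $\mu$. We claim that
\begin{equation}\label{eq:between}
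\fp_\bi\cap\fp_\bj\subset\fp_\bh\subset\fp_\bi+\fp_\bj,\qquad
\cE_\bi\cap\cE_\bj\subset\cE_\bh\subset\cE_\bi+\cE_\bj .
\end{equation}
Each $h_t$ equals $i_t$ or $j_t$, which settles the basis vectors involving one position. For two positions $t,t'$ there is nothing to check unless $\bh$ differs from $\bi$ at one of them, say $j_t=i<i_t$. If $j_{t'}\le i$, then $\bh$ agrees with $\bj$ at both positions. If $j_{t'}>i$ and $i_{t'}>i$, then $h_t<h_{t'}$ and $j_t<j_{t'}$. If $j_{t'}>i$ and $i_{t'}=i$, then $\bi$ and $\bj$ order the two positions in strictly opposite ways. In each case \eqref{eq:between} holds for $e_{tt'}$ and $e_{t't}$.

By \eqref{eq:between}, the lengths add and $e(\bi,\bh)e(\bh,\bj)=e(\bi,\bj)$. The triples of flags in relative positions $(\bi,\bh)$ and $(\bh,\bj)$ thus form an irreducible variety of the same dimension as the orbit of $(\bi,\bj)$. The orbit of the triple $(\bi,\bh,\bj)$ maps isomorphically onto the orbit of the pair, so it is dense. Its boundary has smaller dimension and cannot meet the preimage of that orbit.

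Consequently, the product of classes supported on the closures of these two strata is supported on the closure of the stratum of $\bj$. Its top component is the product of the two top components.

It remains to see that $P_{\bi,\bh}$ and $P_{\bh,\bj}$ generate $P_{\bi,\bj}$. Consider the sets of positions on which $(i_t,j_t)$ takes a given value. Each of them, except the one for the value $(i,i)$, is such a set for $(\bi,\bh)$ or for $(\bh,\bj)$. The power sums over the remaining set are obtained by subtraction from those over $\{t:i_t=i\}$.
\end{proof}

Let $D$ be a simple module as in Theorem \ref{thm:IC}, and let $\mu$ be maximal with $D_\mu\ne0$. The space $D_\mu$ is a simple $\cA_{\mu\mu}$-module that determines $D$. By Lemma \ref{lem:hw} it is a line, on which $\cA_{\mu\mu}$ acts through a character of $P_\mu$. So $D_\mu=D_\bb$ for one $\bb$, which we call the \emph{highest weight} of $D$ and of the corresponding sheaf. Distinct sheaves have distinct highest weights. In particular the $\ch\cG$ are linearly independent.

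\subsection{The Gram--Schmidt recursion}\label{subsec:GS}
For equivariant complexes on $\cE_\beta$, put
\[
\langle\cL,\cL'\rangle=\sum_n\dim\Ext^n_{G_\beta}(\cL,\cL')\,v^n,\qquad G_\beta=\prod_cGL(W_c).
\]
Simple perverse sheaves satisfy $\langle\cG,\cG'\rangle\in\delta_{\cG\cG'}+v\Z[[v]]$.

The $\Ext$ groups between $\cL_\bb$ and $\cL_{\bb'}$ are the equivariant Borel--Moore homology of the fibre product. Its strata are vector bundles over $G_\beta$-orbits. They are indexed by the arrays $A=(A_{ij,c})$ of nonnegative integers with $\sum_jA_{ij,c}=b_{i,c}$ and $\sum_iA_{ij,c}=b'_{j,c}$. The stabilizer of the orbit $A$ has reductive part $\prod GL_{A_{ij,c}}$. There is no odd homology, so
\begin{equation}\label{eq:gram}
\langle\cL_\bb,\cL_{\bb'}\rangle=\sum_Av^{\deg A}\prod_{i,j,c}\ \prod_{e=1}^{A_{ij,c}}\frac1{1-v^{2e}} .
\end{equation}
Here $\deg A$ is the sum of the dimensions of the two smooth varieties, minus twice the dimension of the stratum. Write $i\prec i'$ if $i<i'$ or if $i=i'$ is an even row. Counting basis vectors gives
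\begin{align*}
\deg A={}&\sum A_{ij,0}\,|k_i-k_j|+\sum A_{ij,c-1}A_{i'j',c}\,\big|[i\prec i']-[j\prec j']\big|\\
&-\sum A_{ij,c}A_{i'j',c}\,\big|[i\le i']-[j\le j']\big|,
\end{align*}
where each sum runs over all its indices.

Fix $\beta$ and treat the $\bb$ in decreasing order of their row sums $\mu$. In the split Grothendieck group, with $v$ acting by a shift,
\[
\cL_\bb=\cG_\bb+\sum_\cG m_\cG(v)\,\cG .
\]
Here $\cG_\bb$ is the sheaf of highest weight $\bb$, or zero if there is none. The sum runs over the sheaves whose highest weights have larger row sums. By induction these are known combinations of earlier $\cL_{\bb'}$. The $m_\cG$ are invariant under $v\mapsto v^{-1}$, by the relative hard Lefschetz theorem. They are the unique invariant Laurent polynomials such that
\[
\Big\langle\cL_\bb-\sum_\cG m_\cG\,\cG,\ \cG'\Big\rangle\in v\Z[[v]]\quad\text{for all $\cG'$ in the sum.}
\]
Uniqueness follows by looking at the lowest power of $v$ in the difference of two solutions, and the same argument finds the coefficients one degree at a time. The remainder $\cG_\bb$ is zero exactly when its pairing with itself is zero. Finally $[\cL_\bb:\cG]=m_\cG(1)$. This proves Theorem \ref{thm:D}(a).

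\subsection{Tensoring with the natural module}
Let $D$ be a subquotient of the $S_r$-module $\M_r$. The module $\sF_{q^{2c}}(Y\otimes D)$ is stable, so it equals $Y\otimes\sF_cD$ for an $S_{r+1}$-module $\sF_cD$. We also write $\tf_c$ for $\tf_{q^{2c}}$.

\begin{proposition}\label{prop:F}
We have $\ch\sF_cD=f_c\ch D$.
\end{proposition}
\begin{proof}
The case $r=0$ is clear. We may assume that $r\ge1$ and that $D$ is a submodule. For an $H_r$-module $Q$, let $\cD(Q)$ be the sum of the images of $D$ under all homomorphisms $\M_r\to Q$. The functor $\cD$ commutes with direct sums, $\cD(\M_r)=D$, and $\bigoplus_c\sF_cD=\cD(\M_{r+1})$.

Fix a weight $\mu$ of size $r+1$ and write $X=X_{r+1}$. For each row $j$ used by $\mu$, let $\mu-j$ be obtained by removing one letter $j$. Put $Q_j=\M_{\mu-j}$ and $D_j=D\cap Q_j$. By Theorem \ref{thm:onto},
\[
R=\tM_\mu/H_r\cK_\mu=\bigoplus_jQ_j[X^{\pm1}]\otimes\gamma_j
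\]
is an $(H_r[X^{\pm1}],P_\mu)$-bimodule. Let $R'$ be the kernel of $R\to\M_\mu$. This surjection splits over $H_r$, by Corollary \ref{cor:basis}(a). Hence
\begin{equation}\label{eq:colength}
\cD(\M_\mu)=\cD(R)/(\cD(R)\cap R'),\qquad\dim\cD(\M_\mu)=\sum_jk_j\dim D_j .
\end{equation}

\emph{The generic fibre.} The $X-X_t$, $t\le r$, act invertibly on $R(X)=R\otimes_{\C[X]}\C(X)$. Let $\eta_j\in R(X)$ be the image of $\xi_{(\bi_{\mu-j},j)}$. It equals $m_{\mu-j}\otimes\gamma_j$ plus terms involving the $\gamma_{j'}$ with $j'>j$. So the submodules $R_j=H_r(X)\eta_j$ span $R(X)$.

The algebra $P_\mu$ acts on $\eta_j$ through $P_\mu\subset P_{\mu-j}[X^{\pm1}]$. So its eigenvalues on $R_j$ have the transcendental $X$ in the $j$-th group of variables, and the sum of the $R_j$ is direct. By dimensions, $R_j\simeq Q_j(X)$, with $\eta_j$ corresponding to $m_{\mu-j}$.

\emph{Elements of $R'$.} Write $\bi_{\mu-j}=(i_1,\dots,i_r)$ and put
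\[
\omega_j=(X-1)^{k_j}\prod_{t:\,i_t<j}\frac{(X-q^2X_t)(X-q^{-2}X_t)}{(X-X_t)^2}\prod_{t:\,i_t=j}\frac{X-q^{\pm2}X_t}{X-X_t},
\]
with exponent $+2$ if $j$ is even and $-2$ if $j$ is odd. We claim that
\begin{equation}\label{eq:omega}
R'\ \text{ meets }\ \omega_j\eta_j+\sum_{j'<j}R_{j'} .
\end{equation}
Let $y=(X_1-1)^{k_j}\gamma_j\otimes m_{\mu-j}\in\cK_\mu$. The image of $T_r\cdots T_1y$ lies in $R'$. We have
\[
\tau_r\cdots\tau_1-T_r\cdots T_1=\sum_{t=1}^r\frac{q^{-1}-q}{1-X_t/X}\;T_{t-1}\cdots T_1\;\tau_r\cdots\tau_{t+1}.
\]
The space $\cK_\mu$ is stable under $P$ and $T_2,\dots,T_r$. So, up to denominators $X-X_t$, the right-hand side maps $y$ into $H_r\cK_\mu$. Thus $T_r\cdots T_1y=\tau_r\cdots\tau_1y$ in $R(X)$.

Now $\gamma_j\otimes m_{\mu-j}$ is $\xi_{(j,\bi_{\mu-j})}$ plus terms in the submodules generated, under the localization of $H_1\otimes H_r$, by the $\xi_{(j',\bi_{\mu-j'})}$ with $j'<j$. The product $\tau_r\cdots\tau_1$ intertwines $H_1\otimes H_r$ with $H_r\otimes H_1$ and moves the first letter to the end. Up to constants, crossing a larger letter contributes $1$. Crossing a smaller letter contributes $\tau_t^2$, which is a factor of the first product in $\omega_j$. Crossing an equal letter contributes the value of $\tau_t$ at $T_t=q$ or $T_t=-q^{-1}$, which is a factor of the second product. This proves \eqref{eq:omega}.

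\emph{Comparison of lattices.} Let $\Lambda,\Lambda'$ be $P_\mu$-stable $\C[X^{\pm1}]$-lattices in the same $\C(X)$-space. Put $[\Lambda:\Lambda']=[\Lambda/\Lambda'']-[\Lambda'/\Lambda'']$, where $\Lambda''=\Lambda\cap\Lambda'$, in the Grothendieck group of finite-dimensional $P_\mu[X^{\pm1}]$-modules.

If the space is a direct sum of modules, then $[\Lambda:\operatorname{gr}\Lambda]=0$ for the filtration given by any ordering of the summands. Indeed, for two summands, let $\Lambda_1,\Lambda_2$ be their intersections with $\Lambda$. Then $\Lambda$ and $\operatorname{gr}\Lambda$ contain $\Lambda_1\oplus\Lambda_2$ with isomorphic quotients.

Filter $R$ by the sums $\sum_{j'\ge j}R_{j'}$, and $R'$ by the sums $\sum_{j'\le j}R_{j'}$. Then $\operatorname{gr}_jR=Q_j[X^{\pm1}]$, and $\operatorname{gr}_jR'\supset Q_j[X^{\pm1}]\omega_j$ by \eqref{eq:omega}. On $\C^\times$, the function $\omega_j$ has $k_j$ more zeros than poles. Since $\dim R/R'=\sum k_j\dim Q_j$, these inclusions are equalities.

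It follows that $\operatorname{gr}_j(\cD(R)\cap R')$ lies in $D_j(X)\cap Q_j[X^{\pm1}]\omega_j=D_j[X^{\pm1}]\omega_j$. By \eqref{eq:colength}, these inclusions are equalities too. Hence
\[
[\cD(\M_\mu)]=\sum_j\big[D_j[X^{\pm1}]:D_j[X^{\pm1}]\omega_j\big].
\]
A composition factor of the $P_{\mu-j}$-module $D_j$ at the point $\bb$ contributes the point $\bb+(j,c)$ with multiplicity equal to the order of $\omega_j$ at $X=q^{2c}$. This order is $n_{j,c}(\bb)$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Part (a) was proved in \S\ref{subsec:GS}.

(b) Let $L=Y\otimes D$. By Proposition \ref{prop:F}, $\varphi$ is the largest power of $\sF_c$ that does not kill $L$. Suppose that $\varphi>0$, and put $x=X-q^{2c}$. Then $\tf_cL=Y\otimes D'$, where $D'=x^{\varphi-1}\sF_cD$ is a simple $S_{r+1}$-module.

Each of the $\varphi$ layers $x^b\sF_cD/x^{b+1}\sF_cD$ maps onto $D'$. So $D'$ occurs at least $\varphi$ times in $\sF_cD$. These occurrences account for all copies of $\tf_cL$ in $\sF_cL$. By \ref{C2}, every other composition factor of $\sF_cD$ is killed by $\sF_c^{\varphi-1}$, while $D'$ is not. Now apply Theorem \ref{thm:C} and Proposition \ref{prop:F}.

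(c) The first assertion is Theorem \ref{thm:conn}. Given two sequences, extend the first until its weight is extremal; this is possible by the same theorem. Apply the same extension to the second. By Lemma \ref{lem:St} and the injectivity of the $\tf_c$, the two original sequences give the same module exactly when the second extended sequence gives a nonzero module of the same weight. Part (b) decides this. The number of simple modules is finite, so the enumeration terminates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
(b), (c) By \ref{U3} and Proposition \ref{prop:leaf}, we may assume that $(\sigma,z)$ is a normal form. By Proposition \ref{prop:levi}, the simple modules are the $\Ind(\boxtimes_\zeta L_\zeta)$, where $L_\zeta$ is a twist of a simple $\hopf_{z_{\pi_\zeta}}$-module. By Theorems \ref{thm:B} and \ref{thm:C}, $\dim L_\zeta=d_{\pi_\zeta}|\cG_\zeta|$, and Theorem \ref{thm:D} lists the $L_\zeta$ together with sheaves that represent them.

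The product of the $d_{\pi_\zeta}$ and the index of the induction is $\ell^e2^o$. Here $e$ and $o$ count the even and odd positive roots that do not lie within a column of some $\pi_\zeta$. These numbers are $\frac12\dim O$ and $mn-s(g)$.

(a) We adapt the argument of Friedlander and Parshall \cite{FP}. Suppose first that $\pi$ is a single row of length $k$. Then $\dim\Delta(\lambda)=d_\pi$, so the simple modules are the baby Verma modules. The number $\varphi_i(\Delta(\lambda))$ counts the $u$ with $x_u(\lambda)=i$, so it depends only on the weight. Two simple modules of the same weight are therefore taken by one sequence of operators to the same extremal module, and they coincide. The weights are the multisets of $k$ vertices of an $\ell$-cycle, and there are $\binom{\ell+k-1}{k}$ of them.

In general, represent the class by concatenating the data of the single Jordan blocks, and take these as the blocks of \S\ref{subsec:ind}. Grade $\hopf_z$ by giving $E_u$ and $F_u$ the degrees $1$ and $-1$ when $u$ and $u+1$ lie in different blocks, and all other generators degree zero. Every simple module has a grading, unique up to a shift. Its top component is a simple $U_\fl$-module $M'$, and the module is the unique graded simple quotient of $\Ind M'$. This is a bijection with the simple $U_\fl$-modules of central character $z$, and the formula follows.
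\end{proof}

\subsection{The special linear case and an example}
Let $U'=U_q(\fsl(m|n))$ be the subalgebra generated by the $E_u$, $F_u$ and $(K_uK_{u+1}^{-1})^{\pm1}$. For $c\in\C^\times$, let $L^c$ be the twist of $L$ by the automorphism $K_u\mapsto cK_u$.

\begin{corollary}\label{cor:sl}
Let $L$ be a simple $U$-module, and let $e(L)$ be the number of $c$ with $L^c\simeq L$. The restriction of $L$ to $U'$ is a sum of $e(L)$ non-isomorphic simple modules, each of dimension $\dim L/e(L)$. Every simple $U'$-module arises in this way, and the recursion of Theorem \ref{thm:D} computes $e(L)$.
\end{corollary}
\begin{proof}
We have $U=\bigoplus_{k\in\Z}U'K_1^k$, and $K_1^\ell$ is central. The assertions on restriction are therefore Clifford theory for a cyclic group.

If $L^c\simeq L$, then $c^\ell=1$. The Hamiltonian derivations of the Poisson order commute with these twists, so we may assume that $z$ is in normal form. The twist multiplies $X$ by $c^2$. It induces the automorphism of the crystal that replaces each label $i$ by $c^2i$ and permutes the extremal modules according to their weights. By Theorem \ref{thm:conn} this determines the automorphism, and Theorem \ref{thm:D}(c) decides whether it fixes $L$.
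\end{proof}

\begin{example}
Let $(m|n)=(2|1)$ and let $\varkappa(z)$ be regular unipotent. The shape has an odd row of length $1$ followed by an even row of length $2$, and $d_\pi=2\ell$. Take $W=W_0$, so that $x=0$ and the only datum is $y_2\in W^1$. Write $\bb=(b_{1,0},b_{2,0})$.

For $\dim W=1$, the complexes $\cL_{(1,0)}$ and $\cL_{(0,1)}$ are the constant perverse sheaf on the line and the skyscraper sheaf at the origin. Formula \eqref{eq:n} gives $f_0e^{(0,0)}=e^{(1,0)}+2e^{(0,1)}$ and $f_0e^{(1,0)}=0$. So the skyscraper sheaf represents $\tf_0L_\pi$, an atypical module of dimension $2\ell$.

For $\dim W=2$, the complex $\cL_{(1,1)}$ comes from the blow-up of the plane, and it contains the skyscraper sheaf once. This sheaf therefore has character $e^{(1,1)}+e^{(0,2)}$, which equals $f_0e^{(0,1)}$. It represents $\tf_0^2L_\pi$, which has dimension $4\ell$ and is an extremal baby Verma module.
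\end{example}

\end{document}
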